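\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,times,fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand\PHI{\boldsymbol{\varPhi}}
\newcommand\PSI{\boldsymbol{\varPsi}}
\newcommand\Erw{\mathbb{E}}
\newcommand\pr{\mathbb{P}}
\newcommand\Po{\mathrm{Po}}
\newcommand\Cov{\mathrm{Cov}}
\newcommand\corr{\mathrm{corr}}
\newcommand\cost{\mathrm{cost}}
\newcommand\BP{\mathrm{BP}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}

\begin{document}
\title{Random $k$-SAT Has a Condensation Phase for Every $k\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

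\begin{abstract}
The physics theory behind Survey Propagation predicts that Belief Propagation stops describing the solutions of a random $k$-CNF strictly before the satisfiability threshold. This phenomenon is called condensation, or replica symmetry breaking. So far it has been confirmed only for large $k$, where Survey Propagation Guided Decimation is known to fail. We prove it for every $k\geq3$, and in particular for random $3$-SAT. On an interval of densities below the threshold, the number of satisfying assignments is exponentially smaller than the Belief Propagation prediction. At almost every density in this interval a uniformly random solution has long-range correlations, and no stable algorithm can approximate its marginals or sample it. We also show that a constant fraction of the marginals tend to $0$ or $1$ as the density approaches the threshold.
\end{abstract}

\maketitle

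\section{Introduction}

Fix an integer $k\geq3$ and a density $r>0$. Let $\PHI=\PHI_k(n,r)$ be the conjunction of $\Po(rn)$ independent clauses, each uniform among the $2^k\binom nk$ clauses on $k$ distinct variables. Carenini~\cite{Carenini} proved that there is a threshold $r_k$ such that with high probability (w.h.p.) $\PHI$ is satisfiable if $r<r_k$ and unsatisfiable if $r>r_k$. Its value is known for large $k$~\cite{DSS}.

The cavity method of statistical physics offers two descriptions of the solutions of $\PHI$. The simpler, \emph{replica symmetric} one assumes that two typical variables are nearly independent in a uniformly random solution~\cite{MZ}. Belief Propagation should then give the marginals, and the Bethe formula should give the number of solutions. This description is predicted to break down at a \emph{condensation threshold} strictly below $r_k$, at about $3.86$ for $k=3$ and $9.55$ for $k=4$~\cite{pnas,MRS}. The second description allows replica symmetry to be broken. It led to the Survey Propagation algorithm~\cite{MPZ}, which works very well in experiments with small $k$.

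Hetterich~\cite{Hetterich}, building on the analysis of Belief Propagation in~\cite{BP}, showed that for large $k$ Survey Propagation Guided Decimation fails from density $(1+\eps_k)2^k\ln k/k$ on, where $\eps_k\to0$. Low-degree polynomials fail at a constant multiple of this density~\cite{BH}. Hetterich also points out that the experiments for small $k$ do not tie the success of the algorithm to the geometry it was designed for. Indeed, the rigorous results on replica symmetry breaking concern large $k$, where the algorithm is of no use near $r_k$. For $k=3$ it was not known whether the replica symmetric description fails at any satisfiable density. We prove that it does, for every $k\geq3$.

For $\sigma\in\{-1,1\}^n$ let $H(\sigma)$ be the number of clauses of $\PHI$ that $\sigma$ violates. For $0<\beta<\infty$ put
\[
 Z_\beta=\sum_\sigma e^{-\beta H(\sigma)},\qquad \mu(\sigma)=e^{-\beta H(\sigma)}/Z_\beta .
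\]
The case of main interest is $\beta=\infty$, which is defined by taking limits. Then $Z_\infty$ is the number of satisfying assignments, and $\mu$ is uniform on them whenever there are any. The replica symmetric prediction for $\frac1n\ln Z_\beta$ is the number $\cB_*(r,\beta)$ defined in~\eqref{eq_bethe}. The assumption behind it is that
\[
 \corr_n(r,\beta)=\frac1{n^2}\sum_{u,v=1}^n\Erw\,|\Cov_\mu(\sigma_u,\sigma_v)|
\]
tends to zero.

\begin{theorem}\label{thm_main}
For every $k\geq3$ there are $r_*<r_k$ and $\beta_*<\infty$ with the following properties.
\begin{enumerate}
\item[(i)] For all $r\in(r_*,r_k)$ and all $\beta\in[\beta_*,\infty]$, w.h.p.
\[
 \tfrac1n\ln Z_\beta\leq\cB_*(r,\beta)-(r-r_*)+o(1).
\]
\item[(ii)] For all $r\in(r_*,r_k)$ and all $\beta\in[\beta_*,\infty)$ we have $\liminf_n\corr_n(r,\beta)>0$. For Lebesgue-almost all $r\in(r_*,r_k)$ we have $\limsup_n\corr_n(r,\infty)>0$.
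\end{enumerate}
\end{theorem}

The range of $k$ is best possible, because for random $2$-SAT the replica symmetric formula holds all the way to the threshold~\cite{2sat}. It also holds up to the threshold for random $3$-XORSAT~\cite{DM}, although the solutions of that problem are clustered. So clustering alone does not imply Theorem~\ref{thm_main}.

The theorem has an algorithmic consequence. Let $m(\PHI)\in[-1,1]^n$ be the mean of $\mu$. Call a sequence of maps $\cA$ from formulas to $[-1,1]^n$ \emph{stable} at density $r$ if $\Erw\|\cA(\PHI\wedge C)-\cA(\PHI)\|_1=o(n)$, where $C$ is one more random clause. Any message passing scheme that runs for $o(\ln n)$ rounds is stable, since the new clause reaches only $n^{o(1)}$ variables in expectation.

\begin{corollary}\label{cor_alg}
For every pair $(r,\beta)$ covered by Theorem~\ref{thm_main}\,(ii) and every stable $\cA$,
\[
 \limsup_{n\to\infty}\tfrac1n\Erw\|\cA(\PHI)-m(\PHI)\|_1>0 .
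\]
\end{corollary}

The corollary also applies to the mean output of a randomised algorithm whose runs on $\PHI$ and $\PHI\wedge C$ can be coupled to differ in $o(n)$ variables. Hence no such algorithm samples a uniformly random solution, even up to an error in $o(n)$ variables. Obstructions of this type to sampling go back to~\cite{EMS}.

The main step towards Theorem~\ref{thm_main} is to show that near the threshold many variables are almost frozen. The point of the next statement is that $\eta$ does not depend on $K$.

\begin{theorem}\label{thm_polar}
For every $k\geq3$ there is $\eta>0$ such that for every $K>0$ there are $\eps>0$ and $\beta_0<\infty$ with
\[
 \liminf_{n\to\infty}\pr\left[\mu(\sigma_1=1)\leq e^{-K}\right]\geq\eta
 \qquad\text{for all } r\in[r_k-\eps,r_k),\ \beta\in[\beta_0,\infty].
\]
\end{theorem}

Our proof does not locate the condensation threshold, and the interval $(r_*,r_k)$ that it produces is very short. Nor do we show that \emph{finding} a solution is hard in this interval.

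The closest earlier result is due to Coja-Oghlan, M\"uller and Ravelomanana~\cite{CMR}, who proved that replica symmetry breaks below $r_k$ when $k$ and $\beta<\infty$ are sufficiently large. Condensation is also known for large $k$ in more symmetric models, among them hypergraph $2$-colouring~\cite{CZ}, regular $k$-SAT~\cite{BCreg} and regular NAE-SAT~\cite{SSZ}. These proofs rely on moment computations that are accurate only for large $k$. Frozen variables are known to exist for $k\geq9$~\cite{ART}. For all $k$ and finite $\beta$ the limit of $\frac1n\ln Z_\beta$ is now known to be an infimum over hierarchical trial distributions, see~\cite{Panchenko}. Theorem~\ref{thm_main} shows that the replica symmetric trials do not suffice.

For $k=3$ the known lower bounds on $r_k$ do not even reach the predicted condensation threshold. We therefore argue at $r_k$ itself, without knowing where it is. For this we adapt a deletion estimate of OpenAI~\cite{OAI}, which builds on~\cite{Carenini} and was extended to all $k$ by Panchenko~\cite{Panchenko}. The only numerical information about $r_k$ that matters is an upper bound. For $k\leq6$ we take it from the computer-certified work of Achlioptas and Vorobyev~\cite{AV}.

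\section{The Belief Propagation equations}

Write $\vartheta=1-e^{-\beta}\in(0,1]$. Let $\pi$ be a probability distribution on $[0,1]$ that is invariant under $p\mapsto1-p$. We think of $p\sim\pi$ as the probability that a random literal is false. Let $p_1,p_2,\ldots$ be independent samples from $\pi$. If the literals of a new clause were independent under $\mu$, then adding the clause would decrease $\ln Z_\beta$ on average by
\[
 \cost(\pi)=\Erw\left[-\ln(1-\vartheta p_1\cdots p_k)\right].
\]
We call $\pi$ \emph{admissible} if $\cost(\pi)<\infty$. This is automatic for $\beta<\infty$. For $\beta=\infty$ it implies that $\pi$ has no atoms at $0$ and $1$.

A literal $\ell$ occurs in $\Po(kr/2)$ clauses. Under the same independence assumption, each of them multiplies the weight of setting $\ell$ to false by $e^{-w}$, where
\begin{equation}\label{eq_w}
 w=-\ln(1-\vartheta p_1\cdots p_{k-1}).
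\end{equation}
Accordingly, let $X^+,X^-$ be independent, each a sum of $\Po(kr/2)$ independent copies of $w$. The \emph{Belief Propagation operator} maps $\pi$ to the distribution $\BP(\pi)$ of
\begin{equation}\label{eq_bp}
 p_0=\frac{e^{-X^+}}{e^{-X^+}+e^{-X^-}} .
\end{equation}
The \emph{Bethe formula} and the replica symmetric prediction are
\begin{equation}\label{eq_bethe}
 \cB(r,\beta,\pi)=\Erw\ln\left(e^{-X^+}+e^{-X^-}\right)+(k-1)r\,\cost(\pi),\qquad
 \cB_*(r,\beta)=\inf_{\pi\text{ admissible}}\cB(r,\beta,\pi).
\end{equation}
Since we take the infimum, Theorem~\ref{thm_main}\,(i) applies whichever admissible fixed point of $\BP$ is used to make the prediction. We will need the following two known results.

\begin{fact}[{\cite{FL,PT}, and \cite[Section~6.5]{Talagrand} for odd $k$}]\label{fact_int}
For all $r>0$ and $\beta<\infty$ we have $\limsup_n\frac1n\Erw\ln Z_\beta\leq\cB_*(r,\beta)$.
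\end{fact}

These sources allow a variable to be repeated within a clause. That affects $O(1)$ clauses in expectation and changes $\Erw\ln Z_\beta$ by $O(\beta)$.

\begin{fact}\label{fact_rk}
For all $k\geq3$ the threshold $r_k$ exists~\cite{Carenini}. It is at least $1$~\cite{CR}, and at most $2^k\ln2$ by the first moment bound. Moreover $r_3<4.27$, $r_4<9.94$, $r_5<21.12$ and $r_6<43.38$~\cite{AV}.
\end{fact}

\section{Proof of Theorem~\ref{thm_main}}

We compare two answers to the question of how much one more clause decreases $\ln Z_\beta$. The answer given by Belief Propagation stays bounded up to $r_k$. The true answer tends to infinity as $r\uparrow r_k$ and $\beta\to\infty$. This section states the steps and deduces the theorem. The remaining proofs are in the appendix.

\subsection{The cost of a clause according to Belief Propagation}

\begin{proposition}\label{prop_bp}
There is $A_0=A_0(k)$ such that the following holds for all $r_k/2\leq r'\leq r\leq r_k$ and all $\beta\in(0,\infty]$.
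\begin{enumerate}
\item[(i)] The number $\cB_*(r,\beta)$ is finite, and $\cB_*(r',\beta)\leq\cB_*(r,\beta)+A_0(r-r')$.
\item[(ii)] Every admissible $\pi$ with $\BP(\pi)=\pi$ satisfies $\cost(\pi)\leq A_0$.
\end{enumerate}
\end{proposition}

The reason is that the replica symmetric theory has its own satisfiability threshold, about $4.60$ for $k=3$~\cite{MZ}, and predicts nothing singular before it. We prove that this threshold exceeds $r_k$ for every $k\geq3$.

\subsection{The true cost of a clause}

\subsubsection{Deleting variables}
Consider $N$ variables on which random $k$-clauses arrive at the times of a Poisson process of rate one. Let $\PSI_t$ be the formula at time $t$. Given a non-empty family $\cD$ of sets of variables, call a formula \emph{$\cD$-satisfiable} if for some $D\in\cD$ its clauses that avoid $D$ can be satisfied simultaneously. Let
\[
 T(\cD)=\min\left\{2^kN,\ \inf\{t:\PSI_t\text{ is not $\cD$-satisfiable}\}\right\}.
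\]
For a set $U$ of variables and $j\geq0$ let $\cD[U,j]=\{D\cup D':D\in\cD,\ D'\subset U,\ |D'|\leq j\}$.

\begin{proposition}\label{prop_del}
There is $A_1=A_1(k)$ such that for all large $N$ and all $\cD$, $U$ and $j$,
\[
 \Erw\left[T(\cD[U,j])-T(\cD)\right]\leq A_1|U|^{4/5}j^{1/5}.
\]
\end{proposition}

When $U$ is the set of all variables this is the deletion estimate of~\cite{OAI,Panchenko}. We need it for small $U$. It then says that deleting a small fraction of $U$, however cleverly chosen, buys much less time than $|U|$.

\subsubsection{Pendant clauses}
Fix a small $\nu>0$ and split the variables of $\PHI$ into sets $V_1,V_2$ with $|V_2|=\lfloor\nu n\rfloor$. Call a clause of $\PHI$ \emph{pendant} if exactly one of its variables lies in $V_1$ and its other $k-1$ variables occur in no other clause. Its literal over $V_1$ is its \emph{root}. A pendant clause has no effect on satisfiability, but it makes $\mu$ favour the assignments that satisfy its root.

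The number of pendant clauses with a given root is asymptotically Poisson with mean
\[
 \alpha(r)=\tfrac{kr}2\,\nu^{k-1}e^{-(k-1)kr}\leq\tfrac12 .
\]
Call a literal \emph{$J$-marked} if it is the root of at least $J$ pendant clauses, and put $g_J=\alpha(r_k)^J/J!$. For $r$ close to $r_k$ the number of $J$-marked literals is of order $g_Jn$.

\begin{proposition}\label{prop_pend}
There are $\nu\in(0,\frac14]$, $\zeta>0$ and $J_0$, depending only on $k$, such that for every $J\geq J_0$ there are $\eps,\xi>0$ with the following property. For $r\in[r_k-\eps,r_k]$ and large $n$, with probability at least $1/2$ every assignment that violates at most $\xi n$ clauses of $\PHI$ falsifies at least $\zeta g_Jn$ of the $J$-marked literals.
\end{proposition}

The idea is that the marked literals are a random set, independent of the part of the formula that matters for satisfiability. If we could satisfy almost all of them, we could enlarge the formula beyond the threshold.

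For large $J$ the pendant clauses push each marked literal very strongly towards being true. A fixed fraction of these literals are false nonetheless, so the rest of the formula must push back at least as hard. But the rest of the formula cannot tell which literals are marked. Hence it pushes that hard against a fixed fraction of \emph{all} literals. This is how we obtain Theorem~\ref{thm_polar} in Section~\ref{sec_polar}. The use of rare local configurations to separate two critical points is in the spirit of Aizenman and Grimmett~\cite{AG}.

\subsubsection{The slope of the entropy}
Let $\phi_n(r)=\frac1n\Erw\ln Z_\beta$ if $\beta<\infty$, and $\phi_n(r)=\frac1n\Erw\ln\max\{Z_\infty,1\}$ if $\beta=\infty$. Let $C$ be a random clause independent of $\PHI$, and let $\neg C$ be the set of assignments that violate it.

Differentiating the Poisson distribution shows that $-\phi_n'(r)$ is the expected decrease of the logarithm when $C$ is added. For $\beta<\infty$ the decrease equals $-\ln(1-\vartheta\mu(\neg C))\in[0,\beta]$. For $\beta=\infty$ it is non-negative, and if $\PHI$ is satisfiable it is the minimum of this expression and $\ln Z_\infty$. If $r<r_k$, then w.h.p.\ $\PHI$ is satisfiable and has $\Omega(n)$ isolated variables, so $\ln Z_\infty=\Omega(n)$. Thus for $r<r_k$, all $\beta\in(0,\infty]$ and every fixed $M$,
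\begin{equation}\label{eq_slope}
 -\phi_n'(r)\geq\Erw\min\left\{M,-\ln(1-\vartheta\mu(\neg C))\right\}-o(1).
\end{equation}

\begin{corollary}\label{cor_slope}
Let $K>\ln(k+1)$ and let $\eta,\eps,\beta_0$ be as in Theorem~\ref{thm_polar}. If $r\in[r_k-\eps,r_k)$ and $\max\{\beta_0,K\}\leq\beta\leq\infty$, then
\[
 \liminf_{n\to\infty}\,(-\phi_n'(r))\geq\eta^k(K-\ln(k+1)).
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{thm_polar} and symmetry, the expected fraction of literals that are true with $\mu$-probability at most $e^{-K}$ is at least $\eta-o(1)$. By Jensen's inequality $C$ consists of such literals with probability at least $\eta^k-o(1)$. In that case $1-\vartheta\mu(\neg C)\leq e^{-\beta}+ke^{-K}\leq(k+1)e^{-K}$. Now apply~\eqref{eq_slope} with $M=K$.
\end{proof}

\subsection{Comparing the two}

Let $\pi_{\PHI}$ be the empirical distribution of $\mu(\ell\text{ is false})$ over the $2n$ literals $\ell$. The last ingredient is the standard fact that vanishing correlations lead to the Belief Propagation equations (cf.~\cite{BCbethe,CMR}), in a form that includes $\beta=\infty$.

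\begin{proposition}\label{prop_fix}
Let $r<r_k$ and $\beta\in(0,\infty]$. Suppose that along some sequence of values of $n$ we have $\corr_n(r,\beta)\to0$ and $\phi_n'(r)=O(1)$. Then along a subsequence $\pi_{\PHI}$ converges in distribution to a random measure $\pi$ that almost surely is admissible and satisfies $\BP(\pi)=\pi$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Choose $K$ with $\eta^k(K-\ln(k+1))=A_0+1$. Let $\eps,\beta_0$ be as in Theorem~\ref{thm_polar}, and put $r_*=\max\{r_k-\eps,r_k/2\}$ and $\beta_*=\max\{\beta_0,K\}$. Let $r\in(r_*,r_k)$.

(i) Suppose first that $\beta_*\leq\beta<\infty$. Corollary~\ref{cor_slope} and Fatou's lemma give $\phi_n(r_*)-\phi_n(r)\geq(A_0+1)(r-r_*)-o(1)$. Hence, by Fact~\ref{fact_int} and Proposition~\ref{prop_bp}\,(i),
\[
 \limsup_{n\to\infty}\phi_n(r)\leq\cB_*(r_*,\beta)-(A_0+1)(r-r_*)\leq\cB_*(r,\beta)-(r-r_*).
\]
One clause changes $\ln Z_\beta$ by at most $\beta$, so $\ln Z_\beta$ has variance $O(n)$. This proves (i) for finite $\beta$.

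Next, $Z_\infty\leq Z_\beta$ for all $\beta$. If $\pi$ is admissible for $\beta=\infty$, then monotone convergence of each of the two terms in~\eqref{eq_bethe} shows that $\cB(r,\beta,\pi)\to\cB(r,\infty,\pi)$ as $\beta\to\infty$. Therefore $\limsup_{\beta\to\infty}\cB_*(r,\beta)\leq\cB_*(r,\infty)$, and (i) follows for $\beta=\infty$.

(ii) The hypothesis of Proposition~\ref{prop_fix} cannot hold for any $\beta\in[\beta_*,\infty]$. Otherwise let $\pi$ be the limit that it provides. The interval $I=[1-e^{-K},1]$ is closed, so Theorem~\ref{thm_polar} gives $\Erw\,\pi(I)\geq\eta$. Consequently,
\[
 \Erw\,\cost(\pi)\geq\Erw\left[\pi(I)^k\right](K-\ln(k+1))\geq A_0+1,
\]
which contradicts Proposition~\ref{prop_bp}\,(ii).

For $\beta<\infty$ we have $|\phi_n'|\leq\beta$, so $\corr_n(r,\beta)$ cannot tend to zero along any sequence. For $\beta=\infty$ we have $\int_0^{r_k}|\phi_n'|\leq\ln2$. By Fatou's lemma $\liminf_n|\phi_n'(r)|<\infty$ for almost all $r$, and for these $r\in(r_*,r_k)$ we cannot have $\corr_n(r,\infty)\to0$.
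\end{proof}

\appendix

\section{Proof details}

\subsection{Preliminaries and notation}

Unless stated otherwise, constants depend only on $k$. We use Mecke's formula~\cite[Chapter~4]{LP}. It states that for a Poisson process $\Pi$ with intensity $\lambda$ and $f\geq0$,
\[
 \Erw\sum_{x\in\Pi}f(x,\Pi)=\int\Erw f(x,\Pi+\delta_x)\,\lambda(dx),
\]
and similarly for sums over tuples of distinct points. The clauses of $\PHI$ form a Poisson process. Changing its total intensity $rn$ by $O(1)$, or adding one random clause, changes the distribution of $\PHI$ by $o(1)$ in total variation.

\subsection{Proof of Proposition~\ref{prop_bp}}

Define
\[
 L_3=1.61,\qquad L_4=2.5,\qquad L_5=3.4,\qquad L_{k+2}=L_k+1.61\quad(k\geq4).
\]
Then
\begin{equation}\label{eq_Lk}
 L_k>kr_k/2^k\qquad\text{for all }k\geq3.
\end{equation}
Indeed, for $k=3,4,5,6$ Fact~\ref{fact_rk} bounds the right hand side by $1.602$, $2.485$, $3.3$ and $4.07$, while $L_6=4.11$. For larger $k$ we use $L_7=5.01>7\ln2$, $L_8=5.72>8\ln2$ and $1.61>2\ln2$.

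For $L>0$ let $\Delta_L=W^+-W^-$, where $W^+,W^-$ are independent and each is a sum of $\Po(L)$ independent exponential variables of mean one.

\begin{lemma}\label{lem_tail}
For all $k\geq3$ and $x\geq0$ we have $\pr[|\Delta_{L_k}|>x]\leq e^{-x/(k-1)}$.
\end{lemma}
\begin{proof}
First let $k\in\{3,4,5\}$ and $L=L_k$. Realise $W^+$ as the $P$th point of a Poisson process of rate one, where $P\sim\Po(L)$. Let $Q$ be the number of points of this process in $[0,W^-]$. Then $P$ and $Q$ are independent. Each exponential summand of $W^-$ covers $i$ points with probability $2^{-i-1}$, so
\[
 \pr[Q=0]=e^{-L/2},\qquad
 \pr[Q=q]=e^{-L/2}\,2^{-q}\sum_{i=1}^q\binom{q-1}{i-1}\frac{(L/2)^i}{i!}\quad(q\geq1).
\]
We have $\Delta_L>x$ if and only if $[0,W^-+x]$ contains fewer than $P$ points. Hence
\begin{equation}\label{eq_series}
 \tfrac12e^{-x/(k-1)}-\pr[\Delta_L>x]=e^{-x}\sum_{j\geq0}d_j\frac{x^j}{j!},\qquad
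 d_j=\frac12\left(\frac{k-2}{k-1}\right)^j-a_j,\qquad a_j=\pr[P>Q+j].
\end{equation}
By symmetry $a_0=\pr[\Delta_L>0]=(1-e^{-2L})/2$. Further,
\[
 a_j\leq a_{j-1}-\sum_{q=0}^7\pr[Q=q]\,\pr[P=q+j]\qquad(j\geq1).
\]
Evaluating these sums gives the following upper bounds on $a_j$ and lower bounds on $d_j$.
\[
\begin{array}{c|cccc|rrrr}
k&a_0&a_1&a_2&a_3&d_0&d_1&d_2&d_3\\\hline
3&0.481&0.267&0.117&0.042&0.019&-0.017&0.008&0.020\\
4&0.497&0.339&0.197&0.098&0.003&-0.006&0.025&0.050\\
5&0.500&0.374&0.251&0.150&0.000&0.001&0.030&0.060
\end{array}
\]
In each row $d_0+d_1x+d_2x^2/2\geq0$ for $x\geq0$, because $0.017^2<2\cdot0.019\cdot0.008$ and $0.006^2<2\cdot0.003\cdot0.025$. Since $\pr[P>i+1]\leq\frac L{i+2}\pr[P>i]$, we have $a_{j+1}\leq\frac L5a_j\leq\frac{k-2}{k-1}a_j$ for $j\geq3$. So $d_j\geq0$ for all $j\geq3$, and~\eqref{eq_series} is non-negative. This proves the lemma for $k\leq5$.

For $k\geq4$ we pass from $k$ to $k+2$ by Birnbaum's peakedness argument~\cite{Birnbaum}. The variable $\Delta_{L_{k+2}}$ is a sum of independent copies of $\Delta_{L_k}$ and $\Delta_{L_3}$. Let $\Lambda,\Lambda'$ be independent with density $e^{-|y|}/2$. By induction $|\Delta_{L_k}|$ is stochastically dominated by $(k-1)|\Lambda|$, and $|\Delta_{L_3}|$ by $2|\Lambda'|$.

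If $Y$ is symmetric and unimodal, then $\pr[|Y+y|>x]$ is a non-decreasing function of $|y|$. This applies to multiples of $\Lambda'$. It also applies to $\Delta_L$, which is a sum of $\Po(2L)$ copies of $\Lambda$ and thus a mixture of symmetric log-concave laws. Replacing first $\Delta_{L_3}$ and then $\Delta_{L_k}$, we get
\[
 \pr[|\Delta_{L_{k+2}}|>x]\leq\pr[|(k-1)\Lambda+2\Lambda'|>x].
\]
The density of $(k-1)\Lambda+2\Lambda'$ is symmetric and log-concave, and equals $\frac1{2(k+1)}$ at zero. So the hazard rate of its absolute value is non-decreasing and starts at $\frac1{k+1}$. Hence the right hand side is at most $e^{-x/(k+1)}$.
\end{proof}

\begin{lemma}\label{lem_min}
There is $\kappa\in(0,1)$ such that the following holds for all $r\leq r_k$. Let $c_1,c_2,\ldots$ be i.i.d.\ with values in $[0,\infty)$. Let $Y^+,Y^-$ be independent, each a sum of $\Po(kr/2)$ independent copies of $\min_{i<k}c_i$. Then
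\[
 \Erw\min\{Y^+,Y^-\}\leq(1-\kappa)(k-1)r\,\Erw\min_{i\leq k}c_i .
\]
\end{lemma}
\begin{proof}
Put $L=L_k$, $b(x)=\pr[c_1>x]$ and $y(x)=\frac{kr}2b(x)^{k-1}$. Let $h(u)$ be the Lebesgue measure of $\{x\geq0:y(x)>u\}$. Take independent Poisson processes $\Pi^+,\Pi^-$ of rate one on $(0,\infty)$. We can realise $Y^\pm$ and $W^\pm$ simultaneously as
\[
 Y^\pm=\sum_{u\in\Pi^\pm}h(u),\qquad W^\pm=\sum_{u\in\Pi^\pm,\ u<L}\ln(L/u).
\]
Let $s\in\{+,-\}$ be the sign for which $W^s$ is smaller, with ties broken by a fair coin. Clearly $\min\{Y^+,Y^-\}\leq Y^s$.

Suppose that we add a point $u$ to $\Pi^+$. If $u<L$, then afterwards $s=+$ has probability $\pr[\Delta_L<-\ln(L/u)]$. If $u\geq L$, it has probability $1/2$. By Lemma~\ref{lem_tail}, in both cases the probability is at most $\frac12(u/L)^{1/(k-1)}$. Mecke's formula and symmetry therefore give
\begin{align*}
 \Erw Y^s&\leq\int_0^\infty h(u)\left(\frac uL\right)^{1/(k-1)}du
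 =\frac{k-1}k\,L^{-1/(k-1)}\int_0^\infty y(x)^{k/(k-1)}dx\\
 &=\left(\frac{kr}{2^kL}\right)^{1/(k-1)}(k-1)r\int_0^\infty b(x)^kdx .
\end{align*}
The last integral equals $\Erw\min_{i\leq k}c_i$, so the lemma follows from~\eqref{eq_Lk}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_bp}]
Let $\pi$ be admissible and put $c_i=\min\{\beta,-\ln(1-p_i)\}$. For every $j$,
\[
 \max_{i\leq j}e^{-c_i}\leq1-\vartheta p_1\cdots p_j\leq e^{-\beta}+\sum_{i\leq j}(1-p_i)\leq(j+1)\max_{i\leq j}e^{-c_i}.
\]
Hence
\begin{equation}\label{eq_c}
 w\leq\min_{i<k}c_i\qquad\text{and}\qquad\Erw\min_{i\leq k}c_i\leq\cost(\pi)+\ln(k+1).
\end{equation}
Since $\ln(e^{-X^+}+e^{-X^-})\geq-\min\{X^+,X^-\}$, Lemma~\ref{lem_min} yields
\[
 \cB(r,\beta,\pi)\geq(k-1)r\left(\kappa\,\cost(\pi)-\ln(k+1)\right).
\]
In particular $\cB_*(r,\beta)$ is finite. As $r\geq1/2$, there is also a constant $A$ such that
\begin{equation}\label{eq_coercive}
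 \cB(r,\beta,\pi)\leq\ln2+k^2r\quad\Longrightarrow\quad\cost(\pi)\leq A .
\end{equation}

(i) The point mass at $1/2$ has $\cB<\ln2+k^2r$. By~\eqref{eq_coercive}, the infimum $\cB_*(r,\beta)$ may thus be restricted to $\pi$ with $\cost(\pi)\leq A$. Fix such a $\pi$. We obtain the sums $X^\pm$ at density $r$ from those at density $r'$ by adding $\Po(k(r-r'))$ terms, one at a time. Adding a term $w$ to $X^+$ decreases $\ln(e^{-X^+}+e^{-X^-})$ by at most $w$. The decrease is also at most $\ln2+X^-$, because the logarithm always lies in $[-X^-,\ln2]$. So it is at most
\[
 \ln2+\sum_{w'}\min\{w,w'\},
\]
where $w'$ ranges over the terms of $X^-$ at density $r$. The same holds with the signs exchanged. Since $2k-2\geq k$, \eqref{eq_c} gives $\Erw\min\{w,w'\}\leq A+\ln(k+1)$. The second term of~\eqref{eq_bethe} increases with $r$, so
\[
 \cB(r',\beta,\pi)\leq\cB(r,\beta,\pi)+k(r-r')\left(\ln2+\tfrac{kr_k}2(A+\ln(k+1))\right).
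\]
Taking the infimum over $\pi$ proves (i).

(ii) With $p_0$ from~\eqref{eq_bp}, the quantity $\ln(e^{-X^+}+e^{-X^-})+p_0X^++(1-p_0)X^-$ is the binary entropy of $p_0$. It is therefore at most $\ln2$. By Mecke's formula and symmetry,
\[
 \Erw\left[p_0X^++(1-p_0)X^-\right]=kr\,\Erw\left[w\,\frac{p_0e^{-w}}{1-p_0+p_0e^{-w}}\right],
\]
where $w$ is as in~\eqref{eq_w} and independent of $p_0$. Put $z=1-\vartheta p_1\cdots p_k$ and $z_i=1-\vartheta\prod_{j\leq k,\,j\neq i}p_j$. Then $z=1-p_i+p_iz_i$ and $z_i\leq z$. Because $\BP(\pi)=\pi$, the variable $p_0$ has distribution $\pi$. So the right hand side above equals
\[
 r\,\Erw\sum_{i=1}^k\frac{p_iz_i}z\ln\frac1{z_i}\ \geq\ r\,\Erw\left[\left(k-\sum_{i=1}^k\frac{1-p_i}z\right)\ln\frac1z\right].
\]
We have $1-p_i\leq z$ for all $i$. Hence Bonferroni's inequality gives $z\geq1-p_1\cdots p_k\geq\sum_i(1-p_i)-\binom k2z^2$. The factor in round brackets is thus at least $k-1-\binom k2z$. As $z\ln(1/z)\leq1$, we conclude that
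\[
 \Erw\ln\left(e^{-X^+}+e^{-X^-}\right)\leq\ln2-(k-1)r\,\cost(\pi)+k^2r .
\]
Now~\eqref{eq_coercive} shows that $\cost(\pi)\leq A$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_del}}

We follow the argument of~\cite{OAI,Panchenko} and check that it works for an arbitrary family $\cD$. The comparison of short and long clauses in the next lemma is Carenini's idea~\cite{Carenini}.

Fix $\cD$ and a variable $v$. A \emph{candidate} is a pair $(D,\sigma)$, where $D\in\cD$ and $\sigma$ is an assignment of the $N'=N-1$ variables other than $v$. A clause on these variables \emph{kills} $(D,\sigma)$ if it avoids $D$ and is violated by $\sigma$. A list of clauses \emph{wipes out} a set $S$ of candidates if it kills every member of $S$. Put $\lambda=k2^{k-1}$, and let $q(S)$ be the probability that $\Po(\lambda)$ random $(k-1)$-clauses wipe out $S$.

\begin{lemma}\label{lem_wipe}
There is $c>0$ such that the following holds for large $N$. If $q(S)\geq s\geq1/N$, then the clauses avoiding $v$ that arrive in a time interval of length $x$ fail to wipe out $S$ with probability at most $2\exp(-cxs^{3/2})$.
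\end{lemma}
\begin{proof}
Let $S'$ be any non-empty set of candidates. Let $B$ be the number of variables that lie outside $D$ and take the same value for all $(D,\sigma)\in S'$. A single random $j$-clause wipes out $S'$ with probability
\[
 h_j=\prod_{i=0}^{j-1}\frac{B-i}{2(N'-i)}.
\]
Let $k\leq R\leq N'$. We claim that $R$ random $k$-clauses wipe out $S'$ with probability at least $h_{k-1}-(k/R)^2$. If $B-k+1\geq4N'/R$, then $h_k\geq2h_{k-1}/R$, and the probability is at least $1-e^{-2h_{k-1}}\geq h_{k-1}$. Otherwise $B\leq(k+3)N'/R$, and $h_{k-1}\leq(B/2N')^{k-1}\leq(k/R)^2$. This proves the claim.

Now take $\Po(\lambda)$ random $(k-1)$-clauses and replace them, one at a time, by $R$ random $k$-clauses each. At each step apply the claim to the set $S'$ of members of $S$ that survive all the other clauses. It follows that a block of $R\cdot\Po(\lambda)$ random $k$-clauses wipes out $S$ with probability at least $s-\lambda k^2/R^2$. This is at least $s/2$ for $R=\lceil k\sqrt{2\lambda/s}\,\rceil$, and $R\leq N'$ for large $N$.

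Clauses avoiding $v$ arrive at rate at least $1/2$. Cut them into independent blocks of this kind. By Wald's identity the expected time until one of the blocks wipes out $S$ is at most $4R\lambda/s=O(s^{-3/2})$. So the clauses of an interval of twice this length wipe out $S$ with probability at least $1/2$. Disjoint intervals are independent, and the lemma follows.
\end{proof}

Write $\cD+v=\{D\cup\{v\}:D\in\cD\}$.

\begin{lemma}\label{lem_gain}
Uniformly in $\cD$, $v$ and large $N$ we have $\Erw\left[(T(\cD+v)-T(\cD))^{5/4}\right]=O(1)$.
\end{lemma}
\begin{proof}
Let $S_t$ be the set of candidates that are not killed by the clauses of $\PSI_t$ avoiding $v$. Then $T'=T(\cD+v)$ is the minimum of $2^kN$ and the first time at which $S_t=\emptyset$.

Consider the clauses containing $v$ that arrive by time $2^kN$. Split them according to the sign of $v$ and remove $v$ from them. This gives two lists of $\Po(\lambda)$ random $(k-1)$-clauses, independent of each other and of $(S_t)_t$.

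Let $0<x\leq2^kN$. If $T'-T(\cD)>x$, then $\PSI_{T'-x}$ is not $\cD$-satisfiable. So no member of $S_{T'-x}$ can be extended by either value of $v$, and both lists wipe out $S_{T'-x}$. Hence
\[
 \pr[T'-T(\cD)>x]\leq\Erw\left[q(S_{T'-x})^2\,;\,T'>x\right].
\]
Let $\tau$ be the first time at which $q(S_\tau)\geq s$. If $T'>x$ and $q(S_{T'-x})\geq s$, then $\tau+x\leq T'$, so the clauses avoiding $v$ that arrive in $(\tau,\tau+x)$ do not wipe out $S_\tau$. For $s\geq1/N$, Lemma~\ref{lem_wipe} and the strong Markov property bound the probability of this event by $2\exp(-cxs^{3/2})$. Therefore
\[
 \pr[T'-T(\cD)>x]\leq N^{-2}+\int_0^14s\exp(-cxs^{3/2})\,ds=O(x^{-4/3}).
\]
The lemma follows because $5/4<4/3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_del}]
Write $\cD_i=\cD[U,i]$. Note that $T(\cD_i)$ is the maximum of $T(\{D\})$ over $D\in\cD_i$. Suppose that $T(\cD_i)>T(\cD_{i-1})$. Then the maximum is attained at a set $D\cup D'$ with $D\in\cD$, $D'\subset U$ and $|D'|=i$. This set belongs to $\cD_{i-1}+v$ for each of the $i$ variables $v\in D'$. So in any case
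\[
 i\,(T(\cD_i)-T(\cD_{i-1}))^{5/4}\leq\sum_{v\in U}(T(\cD_{i-1}+v)-T(\cD_{i-1}))^{5/4}.
\]
Lemma~\ref{lem_gain} and Jensen's inequality give $\Erw[T(\cD_i)-T(\cD_{i-1})]=O((|U|/i)^{4/5})$. Summing over $1\leq i\leq j$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_pend}}

\subsubsection{Choice of constants}
Choose $\gamma>0$ with $A_1(2\gamma)^{1/5}\leq1/8$, and then $\nu\in(0,\frac14]$ with $kr_k(2\nu)^{k-1}\leq\gamma/20$. Put $\zeta=\gamma/(9kr_k)$. Given $J$, put
\[
 \delta=g_J/(9kr_k),\qquad u=\lceil\delta n\rceil,\qquad N=n+u .
\]
Thus $\gamma u\geq\zeta g_Jn$. By taking $J_0$ large we may assume that $\delta$ is smaller than any given constant. Choose $\xi>0$ with $2A_1\xi^{1/5}\leq\delta/8$. Finally choose $\eps\in(0,\delta/4]$ so small that
\begin{equation}\label{eq_gJ}
 g_J/2\leq\alpha(r)^J/J!\leq2g_J\qquad\text{for all }r\in[r_k-\eps,r_k].
\end{equation}

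Let $\PHI^\circ$ be $\PHI$ without its pendant clauses. For a set $\cL$ of literals over $V_1$, let $\cE(\cL)$ be the event that some assignment violates at most $\xi n$ clauses of $\PHI^\circ$ and falsifies at most $\gamma u$ members of $\cL$. This event becomes less likely as $\cL$ grows. Let $\cM$ be the set of $J$-marked literals. It suffices to show that $\pr[\cE(\cM)]\leq1/2$ for large $n$.

\subsubsection{The marked literals are a random set}
Reveal all of $\PHI$ except for the $V_1$-literal of each clause that has exactly one variable in $V_1$. This determines which clauses are pendant. Then reveal the missing literals of the clauses that are not pendant. Now $\PHI^\circ$ is known, and the roots are still independent and uniform. Hence, given $\PHI^\circ$ and $|\cM|$, the set $\cM$ is uniform among the sets of that size.

Whether a literal is marked depends only on a neighbourhood of bounded depth in the factor graph. The neighbourhoods of two distinct variables are asymptotically independent. So by Chebyshev's inequality $|\cM|/(2|V_1|)$ converges in probability to $\pr[\Po(\alpha(r))\geq J]$. By~\eqref{eq_gJ} this limit is at least $e^{-1/2}g_J/2$. As $2|V_1|\geq3n/2$, we get
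\begin{equation}\label{eq_M}
 |\cM|\geq g_Jn/3\qquad\text{w.h.p.}
\end{equation}

\subsubsection{Enlarging the formula}
Add a set $U$ of $u$ new variables. Independently of $\PHI$, add \emph{new clauses}, namely clauses that meet $U$, with the same Poisson intensity per clause as in $\PHI$. The resulting formula on $N$ variables is distributed as $\PSI_t$, where
\[
 t=rn\binom Nk\Big/\binom nk=\left(r(1+\delta)^{k-1}+o(1)\right)N .
\]
For small $\delta$ we have $t<2^kN$. Since $r_k\geq1$ and $\eps\leq\delta/4$, we also have $r(1+\delta)^{k-1}\geq r_k+3\delta/2$. The time $T_0=T(\{\emptyset\})$ satisfies $T_0/N\to r_k$ in probability, so
\begin{equation}\label{eq_t}
 t\geq T_0+u\qquad\text{w.h.p.}
\end{equation}

In each new clause that meets $V_1$, select one of its literals over $V_1$ at random. The selected literals are independent, uniform, and independent of $\PHI$. Let $\cL$ be the set that they form. The expected number of new clauses is $rn((1+\delta)^k-1+o(1))\leq2kr_k\delta n=2g_Jn/9$. So $|\cL|\leq g_Jn/3$ w.h.p. Given $\PHI^\circ$ and their sizes, both $\cL$ and $\cM$ are uniform. Hence~\eqref{eq_M} and monotonicity give
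\begin{equation}\label{eq_compare}
 \pr[\cE(\cM)]\leq\pr[\cE(\cL)]+o(1).
\end{equation}

Call a new clause \emph{exceptional} if it does not meet $V_1$, or if its selected literal is also selected in another new clause. For $\delta\leq\nu$ the expected number of the first kind is
\[
 rn\left((\nu+\delta)^k-\nu^k+o(1)\right)\leq kr_k(2\nu)^{k-1}u+o(n)\leq\gamma u/20+o(n).
\]
The expected number of the second kind is $O(\delta u)$. So for small $\delta$, by Markov's inequality, with probability at least $9/10$ there are at most $\gamma u$ exceptional clauses.

Suppose that this bound holds and that $\cE(\cL)$ occurs, with witness $\sigma$. Change $\sigma$ on the $V_2$-variables of the pendant clauses so that all pendant clauses are satisfied. This affects neither $\PHI^\circ$ nor $\cL$. Delete one variable from each clause of $\PHI$ that $\sigma$ violates. Delete one variable of $U$ from each exceptional clause, and from each of the at most $\gamma u$ other new clauses whose selected literal is false. Then $\sigma$ satisfies every clause that avoids the deleted variables. So the enlarged formula is $\cD$-satisfiable, where
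\[
 \cD=\{D\cup D':|D|\leq\xi n,\ D'\subset U,\ |D'|\leq2\gamma u\}.
\]
Two applications of Proposition~\ref{prop_del} give
\[
 \Erw[T(\cD)-T_0]\leq A_1N\xi^{1/5}+A_1u(2\gamma)^{1/5}\leq u/4 .
\]
By~\eqref{eq_t} and Markov's inequality, $\PSI_t$ is $\cD$-satisfiable with probability at most $1/4+o(1)$. Hence $\pr[\cE(\cL)]\leq1/4+1/10+o(1)$. Together with~\eqref{eq_compare} this proves the proposition.\qed

\subsection{Proof of Theorem~\ref{thm_polar}}\label{sec_polar}

Let $\nu,\zeta,J_0$ be as in Proposition~\ref{prop_pend} and put $\eta=\zeta/16$. Given $K$, choose $J\geq J_0$ with $(1-2^{-k})^J\leq\eta e^{-K}$. Let $\eps,\xi$ be as in that proposition, with~\eqref{eq_gJ} in force, and put $\beta_0=\max\{1,1/\xi\}$. Fix $r\in[r_k-\eps,r_k)$ and $\beta\in[\beta_0,\infty]$.

For a literal $\ell$ over $V_1$ let $N_\ell$ be the number of pendant clauses with root $\ell$. We estimate the expectation of
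\[
 F=\sum_\ell\binom{N_\ell}J\,\mu(\ell\text{ is false})
\]
in two ways.

First, $F$ is at least the $\mu$-average number of false $J$-marked literals. W.h.p.\ $\PHI$ is satisfiable. In that case the assignments violating more than $\xi n$ clauses have total mass at most $2^ne^{-\beta\xi n}=o(1)$. So Proposition~\ref{prop_pend} gives
\begin{equation}\label{eq_Flower}
 \Erw F\geq(1/2-o(1))\,\zeta g_Jn .
\end{equation}

Second, we apply Mecke's formula. Fix $\ell$. Consider the sets of $J$ clauses in which each clause consists of $\ell$ and $k-1$ literals over $V_2$, with all $J(k-1)$ variables from $V_2$ distinct. Their total intensity is $(\frac{kr}2\nu^{k-1})^J/J!+o(1)$. When such a set is added to $\PHI$, its clauses are all pendant if and only if these $J(k-1)$ variables do not occur in $\PHI$. This has probability $e^{-J(k-1)kr}+o(1)$. Given this event, $\PHI$ is within $o(1)$ in total variation of $\PHI_k(n',r)$ on the other $n'=n-J(k-1)$ variables.

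Let $p$ be the probability that $\ell$ is false under the measure $\mu$ of this smaller formula. Summing out the $J(k-1)$ variables multiplies the relative weight of the assignments with $\ell$ false by
\[
 \rho=(1-\vartheta2^{1-k})^J\leq(1-2^{-k})^J\leq\eta e^{-K}.
\]
Therefore
\[
 \Erw F=2|V_1|\left(\frac{\alpha(r)^J}{J!}\,\Erw\left[\frac{\rho p}{\rho p+1-p}\right]+o(1)\right).
\]
Comparing with~\eqref{eq_Flower} and using~\eqref{eq_gJ}, we find that the expectation on the right is at least $\zeta/8-o(1)=2\eta-o(1)$. The fraction inside it is always at most $1$, and it is at most $\rho e^K\leq\eta$ if $1-p>e^{-K}$. Hence $\pr[1-p\leq e^{-K}]\geq\eta-o(1)$. Since $n'$ ranges over all large integers and all literals of $\PHI_k(n',r)$ are equivalent, the theorem follows.\qed

\subsection{Proof of Proposition~\ref{prop_fix}}

The space of probability measures on $[0,1]$ is compact. So we may pass to a subsequence along which $\pi_{\PHI}$ converges in distribution to a random symmetric measure $\pi$.

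Let $\langle\cdot\rangle$ denote the average over independent samples $\sigma,\sigma'$ from $\mu$, and write $m=m(\PHI)$. Both $\sigma\cdot\sigma'/n$ and $\sigma\cdot m/n$ have mean $m\cdot m/n$ under $\langle\cdot\rangle$. Their variances are at most $2n^{-2}\sum_{u,v}|\Cov_\mu(\sigma_u,\sigma_v)|$. For fixed $l$ and independent uniform variables $v_1,\ldots,v_l$ we thus get
\[
 \Erw\Big(\Big\langle\prod_{i\leq l}\sigma_{v_i}\Big\rangle-\prod_{i\leq l}m_{v_i}\Big)^2
 =\Erw\left[\langle(\sigma\cdot\sigma'/n)^l\rangle-2\langle(\sigma\cdot m/n)^l\rangle+(m\cdot m/n)^l\right]\to0 .
\]
So the joint distribution under $\mu$ of any fixed number of random literals is w.h.p.\ within $o(1)$ of the product of their marginals. Given $\PHI$, these marginals are independent samples from $\pi_{\PHI}$. We refer to this as \emph{factorisation}.

By factorisation, the right hand side of~\eqref{eq_slope} converges to $\Erw\min\{M,-\ln(1-\vartheta p_1\cdots p_k)\}$, where the $p_i$ are independent samples from $\pi$. The left hand side is bounded. Letting $M\to\infty$ gives $\Erw\,\cost(\pi)<\infty$, so $\pi$ is almost surely admissible.

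Obtain $\PHI'$ from $\PHI$ by adding a variable $x$ and, for each of its two literals, $\Po(kr/2)$ random clauses containing that literal. Then $\PHI'$ is within $o(1)$ of $\PHI_k(n+1,r)$ in total variation. For $\beta=\infty$ both formulas are satisfiable w.h.p. Form $X^\pm$ from the marginals under $\mu$ of the old literals in the new clauses. Since $\pi$ is admissible, $X^+$ and $X^-$ are tight.

By factorisation, the total weights of the assignments of $\PHI'$ with $x$ false and with $x$ true, divided by $Z_\beta(\PHI)$, are $e^{-X^+}+o(1)$ and $e^{-X^-}+o(1)$ in probability. So the probability $p_x$ that $x$ is false in $\PHI'$ is given by~\eqref{eq_bp} up to $o(1)$. Applying factorisation with one more random literal shows that the marginal of that literal changes by $o(1)$ in probability. So the distance between $\pi_{\PHI'}$ and $\pi_{\PHI}$ tends to zero in probability.

Let $f$ be continuous on $[0,1]$, and let $G$ be continuous on the space of measures. By the symmetry among the literals of $\PHI_k(n+1,r)$,
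\[
 \Erw\left[G(\pi_{\PHI'})f(p_x)\right]=\Erw\left[G(\pi_{\PHI'})\int f\,d\pi_{\PHI'}\right]+o(1).
\]
In the limit this reads $\Erw[G(\pi)\int f\,d\BP(\pi)]=\Erw[G(\pi)\int f\,d\pi]$. As $G$ and $f$ are arbitrary, $\BP(\pi)=\pi$ almost surely.\qed

\subsection{Proof of Corollary~\ref{cor_alg}}

Suppose that $\cA$ is stable and that $\Erw\|\cA(\PHI)-m(\PHI)\|_1=o(n)$. The same estimate then holds for $\PHI\wedge C$, whose distribution is within $o(1)$ of that of $\PHI$. Hence $\Erw\|m(\PHI\wedge C)-m(\PHI)\|_1=o(n)$.

If $\beta<\infty$, or if $\PHI\wedge C$ is satisfiable (which holds w.h.p.), then
\[
 |m_v(\PHI\wedge C)-m_v(\PHI)|=\frac{\vartheta\,|\Cov_\mu(\mathbf1_{\neg C},\sigma_v)|}{1-\vartheta\mu(\neg C)}
 \geq\vartheta\,|\Cov_\mu(\mathbf1_{\neg C},\sigma_v)| .
\]
So $\Erw|\Cov_\mu(\mathbf1_{\neg C},\sigma_v)|\to0$ for a uniformly random variable $v$.

Write $\mathbf1_{\neg C}(\sigma)=\prod_{i\leq k}(1-s_i\sigma_{u_i})/2$, where the $s_i$ are independent uniform signs. The average of $-s_1\mathbf1_{\neg C}(\sigma)$ over the signs is $2^{-k}\sigma_{u_1}$. Therefore
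\[
 \corr_n(r,\beta)=\Erw|\Cov_\mu(\sigma_{u_1},\sigma_v)|\leq2^k\,\Erw|\Cov_\mu(\mathbf1_{\neg C},\sigma_v)|\to0,
\]
which contradicts Theorem~\ref{thm_main}\,(ii).\qed

\begin{thebibliography}{50}

\bibitem{2sat}
D.~Achlioptas, A.~Coja-Oghlan, M.~Hahn-Klimroth, J.~Lee, N.~M\"uller, M.~Penschuck, G.~Zhou:
The number of satisfying assignments of random $2$-SAT formulas.
Random Structures and Algorithms {\bf58} (2021) 609--647.

\bibitem{ART}
D.~Achlioptas, F.~Ricci-Tersenghi:
Random formulas have frozen variables.
SIAM J.\ Computing {\bf39} (2009) 260--280.

\bibitem{AV}
D.~Achlioptas, F.~Vorobyev:
The random $k$-SAT threshold is at most the survey propagation prediction.
arXiv 2611.40512 (2026).

\bibitem{AG}
M.~Aizenman, G.~Grimmett:
Strict monotonicity for critical points in percolation and ferromagnetic models.
J.\ Stat.\ Phys.\ {\bf63} (1991) 817--835.

\bibitem{BCreg}
V.~Bapst, A.~Coja-Oghlan:
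The condensation phase transition in the regular $k$-SAT model.
Proc.\ 20th RANDOM (2016).

\bibitem{BCbethe}
V.~Bapst, A.~Coja-Oghlan:
Harnessing the Bethe free energy.
Random Structures and Algorithms {\bf49} (2016) 694--741.

\bibitem{Birnbaum}
Z.~W.~Birnbaum:
On random variables with comparable peakedness.
Ann.\ Math.\ Statist.\ {\bf19} (1948) 76--81.

\bibitem{BH}
G.~Bresler, B.~Huang:
The algorithmic phase transition of random $k$-SAT for low degree polynomials.
Proc.\ 62nd FOCS (2021) 298--309.

\bibitem{Carenini}
G.~Carenini:
A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture.
Electronic Colloquium on Computational Complexity, Report 229 (2026).

\bibitem{CR}
V.~Chv\'atal, B.~Reed:
Mick gets some (the odds are on his side).
Proc.\ 33rd FOCS (1992) 620--627.

\bibitem{BP}
A.~Coja-Oghlan:
On belief propagation guided decimation for random $k$-SAT.
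Proc.\ 22nd SODA (2011) 957--966.

\bibitem{CMR}
A.~Coja-Oghlan, N.~M\"uller, J.~B.~Ravelomanana:
Belief propagation on the random $k$-SAT model.
Ann.\ Appl.\ Probab.\ {\bf32} (2022) 3718--3796.

\bibitem{CZ}
A.~Coja-Oghlan, L.~Zdeborov\'a:
The condensation transition in random hypergraph $2$-coloring.
Proc.\ 23rd SODA (2012) 241--250.

\bibitem{DSS}
J.~Ding, A.~Sly, N.~Sun:
Proof of the satisfiability conjecture for large $k$.
Annals of Mathematics {\bf196} (2022) 1--388.

\bibitem{DM}
O.~Dubois, J.~Mandler:
The $3$-XORSAT threshold.
Proc.\ 43rd FOCS (2002) 769--778.

\bibitem{EMS}
A.~El~Alaoui, A.~Montanari, M.~Sellke:
Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization.
Proc.\ 63rd FOCS (2022) 323--334.

\bibitem{FL}
S.~Franz, M.~Leone:
Replica bounds for optimization problems and diluted spin systems.
J.\ Stat.\ Phys.\ {\bf111} (2003) 535--564.

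\bibitem{Hetterich}
S.~Hetterich:
Analysing Survey Propagation Guided Decimation on random formulas.
Proc.\ 43rd ICALP (2016).

\bibitem{pnas}
F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian, L.~Zdeborov\'a:
Gibbs states and the set of solutions of random constraint satisfaction problems.
Proc.\ National Academy of Sciences {\bf104} (2007) 10318--10323.

\bibitem{LP}
G.~Last, M.~Penrose:
Lectures on the Poisson process.
Cambridge University Press 2017.

\bibitem{MPZ}
M.~M\'ezard, G.~Parisi, R.~Zecchina:
Analytic and algorithmic solution of random satisfiability problems.
Science {\bf297} (2002) 812--815.

\bibitem{MZ}
R.~Monasson, R.~Zecchina:
Statistical mechanics of the random $K$-satisfiability model.
Phys.\ Rev.\ E {\bf56} (1997) 1357--1370.

\bibitem{MRS}
A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian:
Clusters of solutions and replica symmetry breaking in random $k$-satisfiability.
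J.\ Stat.\ Mech.\ (2008) P04004.

\bibitem{OAI}
OpenAI:
Computing the random $3$-SAT threshold.
Preprint, github.com/openai/math (2026).

\bibitem{Panchenko}
D.~Panchenko:
The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula.
arXiv 2611.35973 (2026).

\bibitem{PT}
D.~Panchenko, M.~Talagrand:
Bounds for diluted mean-fields spin glass models.
Probab.\ Theory Relat.\ Fields {\bf130} (2004) 319--336.

\bibitem{SSZ}
A.~Sly, N.~Sun, Y.~Zhang:
The number of solutions for random regular NAE-SAT.
Probab.\ Theory Relat.\ Fields {\bf182} (2022) 1--109.

\bibitem{Talagrand}
M.~Talagrand:
Mean field models for spin glasses, Volume I.
Springer 2011.

\end{thebibliography}

\end{document}
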